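# Existence for non-Markovian systems of backward SDEs, and incomplete-market equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a system of quadratic backward SDEs has a global strong solution whenever its generator is continuous and satisfies the a priori boundedness condition of Xing and Žitković. No Markovian, smallness, triangularity or local Lipschitz assumption is needed. We also prove a Peano theorem: every system with a continuous generator of linear growth has a strong solution, with or without jumps. Consequently, Radner equilibria exist in the incomplete market of Kardaras, Xing and Žitković without their smallness condition, and Nash equilibria exist in a class of path-dependent stochastic differential games. The proofs combine Becherer's truncation method with a new selection lemma.

## 1. Introduction

Let $W$ be a $d$-dimensional Brownian motion on $[0,T]$ with augmented filtration $(\mathcal F_t)$, and write $E_t=E[\,\cdot\mid\mathcal F_t]$. We study

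$$Y_t=\xi+\int_t^T f(s,Y_s,Z_s)\,ds-\int_t^T Z_s\,dW_s,\tag{1}$$

where $Y_t\in\mathbb R^n$, $Z_t\in\mathbb R^{n\times d}$, $\xi$ is $\mathcal F_T$-measurable, and $f(\cdot,y,z)$ is predictable for each $(y,z)$. Solutions are strong: they are adapted to the given filtration, and $\int_0^T(|Z|^2+|f(s,Y,Z)|)\,ds<\infty$ a.s.

We write $z^i$ for the $i$th row of $z$, and $\mathcal H^2$ for the predictable processes in $L^2(dt\otimes dP)$. We say $Z\in\mathrm{bmo}$ if $E_\tau\int_\tau^T|Z|^2dt$ is bounded uniformly over stopping times $\tau$.

### 1.1 Previous results

For $n=1$, existence for continuous generators is due to Lepeltier and San Martín [21] under linear growth, and to Kobylanski [20] and Briand and Hu [6] under quadratic growth. These proofs use the comparison theorem, which fails for systems.

**Quadratic systems.** Their solvability is one of Peng's open problems [22]. Some structure is necessary (Frei and dos Reis [9]), unless the data are small (Tevzadze [23]).

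Xing and Žitković [24] proved global existence under an a priori boundedness condition, called (AB) or, in a weaker form, (wAB). They also need a Bensoussan–Frehse structure condition, Markovian data driven by a nondegenerate diffusion, and a locally Hölder terminal function.

For large non-Markovian data, existence is known for special classes:

- diagonally quadratic systems [14];
- triangular systems satisfying (AB) and Malliavin regularity [16];
- the structured classes of [15] and [7, 8];
- the systems of a two-player game [25].

For general unbounded terminal values, the recent results of [8] allow coupling in $z$ only among components of linear growth.

**Continuous generators of linear growth.** Strong existence is known for Markovian systems (Hamadène, Lepeltier and Peng [11]; see [13] for infinite horizon). It is also known under uniform continuity conditions when $f^i$ depends on $z$ only through $z^i$ [10]. For generators affine in $z$, [5] constructs weak solutions on an enlarged space, with an additional orthogonal martingale. The non-Markovian problem, and the path-dependent games that lead to it, are described as open in [12].

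**Equilibrium.** In the incomplete market of [18], equilibria are known to exist under a smallness condition [18], and for exponential utilities with Markovian endowments [24].

### 1.2 New results

Let $a_1,\dots,a_\ell\in\mathbb R^n$ *positively span* $\mathbb R^n$. This means that

$$p(y):=\max_k a_k\cdot y>0\quad\text{for all }y\ne0.$$

In particular, $p(y)$ is comparable to $|y|$.

**Theorem A.** *Let $f$ be continuous in $(y,z)$. Suppose that, for a constant $\beta\ge0$ and a predictable process $\rho\geq 0$,*

$$a_k\cdot f(t,y,z)\le\rho_t+\beta p(y)+q_k(z),\qquad k=1,\dots,\ell.\tag{2}$$

*(a) Suppose that $q_k(z)=L|z^\top a_k|(1+|z|)$ for some constant $L\ge 0$, and that $\xi$ and $\int_0^T\rho\,dt$ are bounded. Then (1) has a solution with $Y$ bounded and $Z\in\mathrm{bmo}$.*

*(b) Suppose that $q_k(z)=\frac12|z^\top a_k|^2$ and*

$$E\exp\Big(e^{\beta T}p(\xi)+\int_0^Te^{\beta t}\rho_t\,dt\Big)<\infty .$$

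*Then (1) has a solution with $e^{p(Y)}$ of class (D).*

Part (a) covers condition (wAB) of [24], and part (b) covers (AB). For example, part (a) with the vectors $\pm e_i$ solves every continuous system with

$$|f^i|\le L(1+|y|+|z^i||z|)$$

for every bounded $\xi$. The exponential moment in (b) is necessary already for $n=1$, $f=|z|^2/2$ and $\xi\ge0$, because $e^Y$ is then a positive local martingale.

In the next theorem, the filtration may be generated by $W$ together with an independent Poisson random measure with Lévy measure $\nu$. Then $z$ ranges over the separable Hilbert space $\mathbb H=\mathbb R^{n\times d}\times L^2(\nu;\mathbb R^n)$. We write $\int Z\,dM$ for the sum of the Brownian and compensated Poisson integrals. The Brownian case is $\nu=0$.

**Theorem B.** *Let $\xi\in L^2$ and $|f(t,y,z)|\le\rho_t+L(|y|+|z|)$ with $\rho\in\mathcal H^2$. Then there are a càdlàg adapted $Y$ and $Z,F\in\mathcal H^2$ such that*

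$$Y_t=\xi+\int_t^TF_s\,ds-\int_t^TZ_s\,dM_s\tag{3}$$

*and, $dt\otimes dP$-a.e.,*

$$F_t\in\bigcap_{\varepsilon>0}\overline{\operatorname{co}}\,\{f(t,x):|x-(Y_t,Z_t)|\le\varepsilon\}.\tag{4}$$

*In particular, if $f$ is continuous in $(y,z)$, then $F_t=f(t,Y_t,Z_t)$ a.e., so the BSDE has a strong solution.*

Theorem C in Section 6 removes the smallness condition from the equilibrium existence theorem of [18]. Theorem D in Section 7 treats path-dependent games.

These are existence results, and the proof is not constructive. Uniqueness fails at this generality, already for ordinary differential equations. Several of the papers cited above also prove uniqueness, or cover generators that do not satisfy (2).

### 1.3 Method

To solve BSDEs with jumps without a comparison theorem, Becherer [3, Theorem 3.5] truncates the generator at an explicit barrier and solves the resulting Lipschitz equation. One-sided conditional estimates then show that the barrier is never crossed.

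For systems, this idea controls $Y$, but it does not remove the approximation in $z$. However, the estimates remain valid when the level of approximation is an arbitrary bounded predictable process. The resulting approximate solutions can be pasted together along events. We show that pasting and a pointwise bound suffice to produce a convergent sequence.

## 2. The selection lemma

Let $D_j=\{iT2^{-j}:0\le i\le2^j\}$ and $D=\bigcup_jD_j$. In both of our settings $\mathcal F_T$ is countably generated up to null sets, so $L^0(\mathcal F_T)$ is separable.

**Lemma 1.** *Let $\mathcal A_1\supset\mathcal A_2\supset\cdots$ be nonempty sets of adapted $\mathbb R^n$-valued processes with the following properties.*

*(i) For each $t\in D$ there is a finite random variable $G_t$ such that $|Y_t|\le G_t$ a.s. for all $Y\in\mathcal A_1$.*

*(ii) If $Y,Y'\in\mathcal A_m$, $s\in D$ and $A\in\mathcal F_s$, then some $Y''\in\mathcal A_m$ equals $1_AY+1_{A^c}Y'$ on $[s,T]$.*

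*Then there are $Y^m\in\mathcal A_m$ such that $Y^m_t$ converges in probability for every $t\in D$.*

We use the measurable Bolzano–Weierstrass lemma [17]. It states that if $(\eta_j)$ are $\mathcal G$-measurable random vectors in $\mathbb R^n$ with $\sup_j|\eta_j|<\infty$ a.s., then there are $\mathcal G$-measurable positive integers $j_1<j_2<\cdots$ such that $\eta_{j_k}$ converges a.s.

The sets constructed below resemble the self-generating sets of continuation values in repeated games [1]. A transfinite decreasing family of random compact convex sets is used in [25].

*Proof.* For a nonempty finite $I\subset D$, let

$$X_I=\prod_{t\in I}\{\eta\in L^0(\mathcal F_t;\mathbb R^n):|\eta|\le G_t\},\qquad d_I(x,x')=\sum_{t\in I}E\big[1\wedge|x_t-x_t'|\big].$$

This is a complete separable metric space. Let $\pi_I$ denote restriction to the times in $I$. Call a family $K=(K_I)$ of nonempty closed sets $K_I\subset X_I$ a *system* if:

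- **(S1)** $\pi_IK_J\subset K_I$ whenever $I\subset J$;
- **(S2)** $1_Ax+1_{A^c}x'\in K_I$ whenever $x,x'\in K_I$ and $A\in\mathcal F_{\min I}$;
- **(S3)** $\pi_IK_{I\cup\{s\}}=K_I$ whenever $s\in D$ and $s<\min I$.

**Step 1: decreasing limits.** Let $\Lambda^j=(\Lambda^j_I)$, $j\geq1$, be families of nonempty sets, not necessarily closed, that satisfy (S1) and (S2). Suppose that $\Lambda^{j+1}_I\subset\Lambda^j_I$, and that each instance of (S3) holds for all large $j$. We claim that

$$K_I=\bigcap_j\overline{\Lambda^j_I}$$

defines a system.

Properties (S1) and (S2) pass to closures and intersections. To prove (S3), let $x\in K_I$, $s<\min I$ and $J=I\cup\{s\}$. For large $j$, the point $x$ lies in the closure of $\pi_I\Lambda^j_J$. We can therefore choose $x^j\in\Lambda^j_J$ with $\pi_Ix^j\to x$ a.s.

Choose $\mathcal F_s$-measurable integers $j_1<j_2<\cdots$ such that $x^{j_k}_s$ converges a.s. Then $x^{j_k}$ converges a.s. to some $\bar x\in X_J$ with $\pi_I\bar x=x$.

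For $l\ge k$, the element $x^{j_k\wedge l}$ is obtained by pasting $x^k,\dots,x^l\in\Lambda^k_J$ along a finite $\mathcal F_s$-partition. By (S2) it belongs to $\Lambda_J^k$. Letting $l\to\infty$ gives $x^{j_k}\in\overline{\Lambda^k_J}$. Hence $\bar x\in K_J$, which proves (S3).

The same argument, applied to arbitrary $x^j\in\Lambda^j_{\{s\}}$, shows that $K_{\{s\}}\neq\emptyset$. Adding times in decreasing order and using (S3), we see that every $K_I$ is nonempty.

**Step 2: a minimal system.** By (ii), Step 1 applies to $\Lambda^j_I=\pi_I\mathcal A_j$. It gives a system $K^0$. Order the systems contained in $K^0$ by inclusion of all components.

Consider a nonempty chain of such systems. In a separable metric space, an intersection of closed sets equals the intersection of countably many of them. There are only countably many $I$. So the componentwise intersection of the chain is the intersection of a decreasing sequence of its members, and it is a system by Step 1. Zorn's lemma gives a minimal system $K\subset K^0$.

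**Step 3: the projections of $K$ have dense range.** Put $\Lambda^j_I=\pi_IK_{I\cup D_j}\subset K_I$. These sets are nonempty, decrease in $j$, and satisfy (S1). They satisfy (S3) as soon as $s\in D_j$.

To check (S2), let $J=(I\cup D_j)\cap[\min I,T]$. Repeated use of (S3) for $K$ gives $\Lambda^j_I=\pi_IK_J$. Since $\min J=\min I$, property (S2) for $K_J$ gives (S2) for $\Lambda^j_I$.

By Step 1, the sets $\bigcap_j\overline{\Lambda^j_I}$ form a system contained in $K$. By minimality it equals $K$. Therefore $\pi_IK_{D_j}$ is dense in $K_I$ whenever $I\subset D_j$.

**Step 4: conclusion.** As in the abstract Mittag-Leffler theorem, choose $x^j\in K_{D_j}$ recursively so that

$$d_{D_j}(\pi_{D_j}x^{j+1},x^j)\le2^{-j}.$$

Since $K\subset K^0$, there are $Y^j\in\mathcal A_j$ with $d_{D_j}(\pi_{D_j}Y^j,x^j)\le2^{-j}$. For each $t\in D$, the sequence $(Y^j_t)$ is Cauchy in probability. ∎

## 3. Approximate solutions

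Write $x=(y,z)\in\mathbb X=\mathbb R^n\times\mathbb H$. In this section, assume that $\xi\in L^2$ and $|f(t,x)|\le C(r_t+|x|^2)$ for a finite predictable process $r\ge1$.

Take numbers $0<\varepsilon_m\le1/m$ and finite sets $S_1\subset S_2\subset\cdots$ that contain $0$ and have dense union in $\mathbb X$. For $e\in S_m$, put

$$\phi_{m,e}(x)=\big(\operatorname{dist}(x,S_m)+\varepsilon_m-|x-e|\big)^+ .$$

With $\chi_m(x)=1\wedge(m+1-|x|)^+$, define

$$f_m(t,x)=1_{\{r_t\le m\}}\,\chi_m(x)\,\frac{\sum_{e\in S_m}\phi_{m,e}(x)f(t,e)}{\sum_{e\in S_m}\phi_{m,e}(x)}.\tag{5}$$

The weights are bounded and Lipschitz, and the denominator is at least $\varepsilon_m$. Thus each $f_m$ is bounded and Lipschitz in $x$, uniformly in $(t,\omega)$.

Only points with $|e-x|\le\operatorname{dist}(x,S_m)+\varepsilon_m$ contribute to (5). This gives the following property at each $(t,\omega)$.

**(P)** *Let $x_m\to x$, $N_m\ge m$ and $\varepsilon>0$. For all large $m$, the vector $f_{N_m}(t,x_m)$ is a convex combination of values $f(t,e)$ with $|e-x|\le\varepsilon$.*

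Let $N\geq1$ be a bounded, predictable, integer-valued process. The generator $f_{N_t}(t,x)$ is bounded and uniformly Lipschitz. The BSDE with this generator and terminal value $\xi$ therefore has a unique square-integrable solution $(Y,Z)$, on $[0,T]$ and on each $[s,T]$; see [3, Proposition 3.2]. We call it an *approximate solution*, and write $F_t=f_{N_t}(t,Y_{t-},Z_t)$.

Let $\mathcal A_m$ be the set of processes $Y$ obtained from all such $N\ge m$. These sets are nonempty and decreasing.

They also satisfy condition (ii) of Lemma 1. Indeed, if $Y,Y'$ come from $N,N'$, take

$$N''=m1_{[0,s]}+(1_AN+1_{A^c}N')1_{(s,T]}.$$

By uniqueness on $[s,T]$, the corresponding solution equals $1_AY+1_{A^c}Y'$ there.

## 4. Proof of Theorem B

Use Section 3 with $r=1+\rho$. The points contributing to (5) satisfy $|e|\le2|x|+1$. Hence $|f_m(t,x)|\le C(r_t+|x|)$, with $C$ independent of $m$.

Apply Itô's formula to $e^{ct}|Y_t|^2$ with $c$ large. This gives, for every approximate solution,

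$$|Y_t|^2+E_t\int_t^T|Z_s|^2ds\le C\,E_t\Big[|\xi|^2+\int_0^Tr_s^2\,ds\Big],\tag{6}$$

where $C$ depends only on $L$ and $T$. In particular, the processes $F$ are bounded in $\mathcal H^2$.

Lemma 1 gives approximate solutions $(Y^m,Z^m,F^m)$, with $N^m\ge m$, such that $Y^m_u$ converges in probability for each $u\in D$. By (6), it also converges in $L^2$.

For $t\le u\in D$, we have $Y^m_t=E_t[Y^m_u+\int_t^uF^m_sds]$. Therefore

$$\|Y^m_t-Y^l_t\|_{L^2}\le\|Y^m_u-Y^l_u\|_{L^2}+C\sqrt{u-t}.$$

Taking $u$ in a fine dyadic grid shows that $\sup_t\|Y^m_t-Y^l_t\|_{L^2}\to0$ as $m,l\to\infty$. Itô's formula now gives

$$E\int_0^T|Z^m-Z^l|^2dt\le2E\int_0^T|Y^m-Y^l|\,|F^m-F^l|\,dt\longrightarrow0.$$

Along a subsequence, $(Y^m,Z^m)\to(Y,Z)$ in $L^2(dt\otimes dP)$ and a.e., while $F^m\to F$ weakly in $\mathcal H^2$. Taking weak limits in the equation gives (3) for each $t$, and (3) provides a càdlàg version of $Y$.

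By Mazur's lemma, there are convex combinations of $\{F^l:l\ge m\}$ that converge a.e. to $F$ as $m\to\infty$. Together with (P), this proves (4). ∎

## 5. Proof of Theorem A

From now on the filtration is Brownian, so all martingales are continuous. With quadratic growth, the drifts of the approximate solutions could concentrate on short time intervals. The next two lemmas exclude this.

### 5.1 Two convergence lemmas

Let $\mathcal C\subset\mathbb R^n$ be closed. A *separating family* on $\mathcal C$ is a countable set $\Psi$ of nonnegative adapted random fields $\psi_t(y)$, continuous in $(t,y)$, such that for every $(t,\omega)$ and all $y,y'\in\mathcal C$,

$$\psi_t(y)\le\psi_t(y')\ \text{ for all }\psi\in\Psi\quad\Longrightarrow\quad y=y'.\tag{7}$$

**Lemma 2.** *Let $Y^m$ be continuous adapted $\mathcal C$-valued processes with $Y^m_T=\xi$ and $\sup_{m,t}|Y^m_t|<\infty$ a.s. Suppose that $Y^m_t$ converges in probability for each $t\in D$. Suppose also that $\psi_t(Y^m_t)$ is a submartingale for every $m$ and every $\psi$ in a separating family $\Psi$. Then a subsequence of $(Y^m)$ converges uniformly on $[0,T]$, a.s.*

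*Proof.* Passing to a subsequence, we may assume that $Y^m_t\to y_t$ a.s. for all $t\in D$. For $\psi\in\Psi$, put $S^m_t=\psi_t(Y^m_t)$. Since $0\le S^m_t\le E_t\psi_T(\xi)$, we have $S^m_t\to\psi_t(y_t)$ in $L^1$ for $t\in D$.

Thus $(\psi_t(y_t))_{t\in D}$ is a submartingale. Almost surely, it has one-sided limits along $D$ at every time. The bounded path $y$ then has such limits too, because two cluster points on the same side of $t$ give the same value to every $\psi_t$, and so coincide by (7).

Put $Y_t=y_{t+}$ for $t<T$, and $Y_T=\xi$. Then $Y$ is càdlàg and adapted, and $S_t=\psi_t(Y_t)$ is a nonnegative submartingale. For $t\in D$, the submartingale inequality gives $\psi_t(y_t)\le E_tS_t=\psi_t(Y_t)$. By (7), $Y_t=y_t$ a.s.

In the Doob–Meyer decomposition, $S$ is the sum of a continuous martingale and an integrable increasing process $A$. Hence $\psi_t(Y_{t-})\le\psi_t(Y_t)$ for all $t$ and all $\psi$. By (7), $Y$ is continuous. Therefore $S$ and $A$ are continuous.

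Let $t_i$ be the points of $D_j$. For $t\in[t_{i-1},t_i]$,

$$S^m_t-S_t\le E_t[S^m_{t_i}-S_{t_i}]+E_t[A_{t_i}-A_t]\le E_t\,\eta_{m,j},$$

where

$$\eta_{m,j}=\sum_i|S^m_{t_i}-S_{t_i}|+\max_i(A_{t_i}-A_{t_{i-1}}).$$

Since $A$ is continuous and integrable, $\lim_j\limsup_mE\eta_{m,j}=0$. Doob's maximal inequality gives $\sup_t(S^m_t-S_t)^+\to0$ in probability. Along a further subsequence, this holds a.s. for all $\psi\in\Psi$ at once.

Fix such an $\omega$. If $Y^m$ did not converge uniformly to $Y$, then along a subsequence we would have $t_m\to t$ and $Y^m_{t_m}\to y\ne Y_t$. But then $\psi_t(y)\le\psi_t(Y_t)$ for all $\psi$, contradicting (7). ∎

The next lemma is a variant of known stability results for quadratic semimartingales; compare [2].

**Lemma 3.** *Let $dY^m=-F^mdt+Z^mdW$, where $Z^m\in\mathcal H^2$ and $|F^m|\le C_1(r+|Z^m|^2)$ for a predictable $r\ge0$ with $\int_0^Tr\,dt<\infty$ a.s. If $Y^m$ converges uniformly a.s., then $\int_0^T|Z^m-Z^l|^2dt\to0$ in probability as $m,l\to\infty$.*

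*Proof.* All stopping times below are capped at $T$. Let $\delta=1/(4C_1)$ and $\sigma^m_0=0$. Let $\sigma^m_{i+1}$ be the first time after $\sigma^m_i$ at which $|Y^m-Y^m_{\sigma_i^m}|$ reaches $\delta$. Let $\tau_J$ be the first time at which $\int_0^tr\,ds$ reaches the integer $J$.

On $[\sigma^m_i,\sigma^m_{i+1}]$, the process $|Y^m-Y^m_{\sigma^m_i}|^2$ has drift at least

$$|Z^m|^2-2\delta|F^m|\ge\tfrac12(|Z^m|^2-r).$$

Summing over $i<J$ gives

$$E\int_0^{\sigma^m_J\wedge\tau_J}|Z^m|^2dt\le2J\delta^2+J.$$

The paths $(Y^m)_m$ are a.s. equicontinuous, so $\sup_mP(\sigma^m_J\wedge\tau_J<T)\to0$ as $J\to\infty$. It follows that $\int_0^T|Z^m|^2dt$, and hence $\int_0^T|F^m|dt$, is bounded in probability.

Now let $\tau$ be the first time at which $|Y^m-Y^l|\ge\varepsilon$ or $\int_0^t(|F^m|+|F^l|)ds\ge J$. Itô's formula gives

$$E\int_0^\tau|Z^m-Z^l|^2dt\le\varepsilon^2+2\varepsilon J.$$

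Moreover, $\limsup_{m,l}P(\tau<T)$ tends to $0$ as $J\to\infty$, uniformly in $\varepsilon>0$. Choosing first $J$ large and then $\varepsilon$ small proves the claim. ∎

### 5.2 Truncation at a barrier

We first define a continuous adapted barrier $b\ge0$. In case (a), let

$$b_t=c_0e^{\beta(T-t)},\qquad c_0=\|p(\xi)\|_\infty+\Big\|\int_0^T\rho\,dt\Big\|_\infty+T.$$

In case (b), in the spirit of [6], define $b$ by

$$e^{\beta t}b_t+\int_0^te^{\beta s}(\rho_s+1)\,ds=\log\Theta_t,$$

where

$$\Theta_t=E_t\exp\Big(e^{\beta T}p(\xi)+\int_0^Te^{\beta s}(\rho_s+1)\,ds\Big).$$

In both cases put $r=\rho+\beta b+1$. Note that $\xi\in L^2$.

Following [3], we truncate at the barrier. Let $\kappa_t(y)=y$ if $p(y)\le b_t$, and $\kappa_t(y)=b_ty/p(y)$ otherwise. The generator $\tilde f(t,y,z)=f(t,\kappa_t(y),z)$ is continuous in $(y,z)$ and satisfies

$$a_k\cdot\tilde f(t,y,z)\le r_t-1+q_k(z).$$

Since $p$ is comparable to the norm, $|\tilde f|\le C(r+|z|^2)$.

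Apply Section 3 to $\tilde f$. The space $\mathbb X$ is now finite-dimensional. Choose $\varepsilon_m$ so small that $|q_k(z)-q_k(z')|\le1$ whenever $|z|\le m+1$ and $|z-z'|\le2\varepsilon_m$. Choose $S_m$ to be $\varepsilon_m$-dense in the ball of radius $m+1$.

The cutoff factors in (5) lie in $[0,1]$, and $r+q_k\geq0$. Hence every approximate solution satisfies

$$a_k\cdot F_t\le r_t+q_k(Z_t)\ \text{ for all }k,\qquad |F_t|\le C_1(r_t+|Z_t|^2),\tag{8}$$

with $C_1$ independent of $N$.

**Lemma 4.** *Every approximate solution satisfies $p(Y)\le b$. Moreover, there are a closed set $\mathcal C$ and a separating family $\Psi$ on it such that, for every approximate solution, $Y$ takes values in $\mathcal C$ and $\psi_t(Y_t)$ is a submartingale for each $\psi\in\Psi$.*

*Proof in case (b).* Write $d\log\Theta=\zeta\cdot dW-\frac12|\zeta|^2dt$. Then

$$db+r\,dt=e^{-\beta t}\zeta\cdot dW-\tfrac12e^{-\beta t}|\zeta|^2dt.$$

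Since $e^{-2\beta t}\le e^{-\beta t}$, the process $R_t=\exp(b_t+\int_0^tr\,ds)$ is a positive local supermartingale, and hence a supermartingale. Also $b_T=p(\xi)$.

Let $\mathcal C=\mathbb R^n$ and

$$\psi^k_t(y)=\exp\Big(a_k\cdot y+\int_0^tr\,ds\Big).$$

This family is separating because the $a_k$ positively span.

By (8) and Itô's formula, $\psi^k_t(Y_t)$ is a local submartingale. The drift $F$ of a fixed approximate solution is bounded, so $Y_t-E_t\xi$ is bounded. Jensen's inequality gives

$$\psi^k_t(Y_t)\le C E_t\psi_T^k(\xi)\le CE_tR_T,$$

where $C$ may depend on the solution. Thus $\psi^k_t(Y_t)$ is of class (D) and is a true submartingale. Consequently $\psi^k_t(Y_t)\le E_tR_T\le R_t$, which says that $a_k\cdot Y_t\le b_t$.

*Proof in case (a).* Put $w_k=Z^\top a_k$ and $\Gamma=L(1+|Z|)$.

For a fixed approximate solution, $Y$ is bounded, and $F=0$ where $|Z|>N+1$. Hence (8) gives $a_k\cdot F\le r+\gamma\cdot w_k$ for the bounded process

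$$\gamma=\Gamma\,\frac{w_k}{|w_k|}\,1_{\{w_k\neq0,\ |Z|\le N+1\}}.$$

Under the measure with density $\mathcal E(\int\gamma\cdot dW)_T$, the process $a_k\cdot Y+\int_0^\cdot r\,ds$ is a bounded submartingale. Therefore

$$a_k\cdot Y_t\le c_0+\beta\int_t^Tb_s\,ds=b_t.$$

Let $\mathcal C=\{p\le b_0\}$, which is compact. We build $\Psi$ from nested exponentials, a device of Bensoussan and Frehse [4]. Fix $c$ such that $u_k(y):=a_k\cdot y+c\ge0$ on $\mathcal C$ for all $k$. For positive integers $\alpha_k$, to be chosen below, define

$$H_{\ell+1}=0,\qquad H_k=\exp(\alpha_ku_k^2+H_{k+1}),\qquad P_k=H_1\cdots H_k .$$

Evaluate these functions at $Y$, and set

$$\eta_{\ell+1}=0,\qquad \eta_k=2\alpha_ku_kw_k+H_{k+1}\eta_{k+1}.$$

By Itô's formula and downward induction, $H_k(Y)$ has diffusion coefficient $H_k\eta_k$, and $H_1(Y)$ has drift

$$\mathcal D=\sum_{k=1}^\ell P_k\Big(\alpha_k|w_k|^2+\tfrac12|\eta_k|^2-2\alpha_ku_k\,a_k\cdot F\Big).$$

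We have $2\alpha_ku_kP_kw_k=P_k\eta_k-P_{k+1}\eta_{k+1}$, with $P_{\ell+1}=0$. Hence

$$\Gamma\sum_k2\alpha_ku_kP_k|w_k|\le2\Gamma\sum_kP_k|\eta_k|\le\sum_kP_k\big(\tfrac12|\eta_k|^2+2\Gamma^2\big).$$

Now use $a_k\cdot F\le r+\Gamma|w_k|$, together with $u_k\ge0$, $1\le P_k\le P_\ell$ and $r\ge1$. This gives

$$\mathcal D\ge\sum_k\alpha_kP_k|w_k|^2-4\ell L^2P_\ell|Z|^2-C_\alpha r,$$

where $C_\alpha$ does not depend on the solution.

The $a_k$ span $\mathbb R^n$, so $|Z|^2\le c_1\sum_k|w_k|^2$ for some $c_1$. The ratio $P_\ell/P_k$ involves only $\alpha_{k+1},\dots,\alpha_\ell$. We can therefore choose $\alpha_\ell,\alpha_{\ell-1},\dots,\alpha_1$, in this order, so that

$$\alpha_k\ge c_1(4\ell L^2+1)\max_{\mathcal C}(P_\ell/P_k).$$

With this choice,

$$\mathcal D\ge|Z|^2-C_\alpha r.\tag{9}$$

So for $\psi_t(y)=H_1(y)+C_\alpha\int_0^tr\,ds$, the process $\psi_t(Y_t)$ is a bounded submartingale.

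The integer $\alpha_1$ is chosen last. It may be arbitrarily large while $H_2$ stays fixed. If $y,y'\in\mathcal C$ and $a_1\cdot y>a_1\cdot y'$, then $H_1(y)>H_1(y')$ for large $\alpha_1$.

Let $\Psi$ consist of the fields $\psi$ obtained from all orderings of the vectors $a_k$ and all admissible integers $\alpha_k$. If $y\ne y'$, then $a_k\cdot y>a_k\cdot y'$ for some $k$. Placing that vector first gives $\psi\in\Psi$ with $\psi_t(y)>\psi_t(y')$. This proves (7). ∎

### 5.3 Passage to the limit

By Lemma 4 and Section 3, the sets $\mathcal A_m$ satisfy the hypotheses of Lemma 1. Apply Lemmas 1, 2 and 3 in turn. After passing to a subsequence, we obtain approximate solutions with $N^m\ge m$ and a pair $(Y,Z)$ such that, a.s.,

$$\sup_t|Y^m_t-Y_t|\to0,\qquad\sum_m\|Z^m-Z\|_{L^2[0,T]}<\infty .$$

Thus $Z^m\to Z$ a.e., and $\sup_m|Z^m|\in L^2[0,T]$ a.s.

By (P) and continuity, $F^m\to\tilde f(\cdot,Y,Z)$ a.e. By (8) and dominated convergence, this convergence also holds in $L^1[0,T]$, a.s. The stochastic integrals converge uniformly in probability. So $(Y,Z)$ solves the BSDE with generator $\tilde f$.

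Since $p(Y)\le b$, the truncation is never active, and $(Y,Z)$ solves (1).

In case (b), $e^{p(Y)}\le e^b\le\Theta$, so $e^{p(Y)}$ is of class (D). In case (a), the limit takes values in $\mathcal C$ and satisfies (8), so (9) holds for it too. Localization gives

$$E_\tau\int_\tau^T|Z|^2dt\le\max_{\mathcal C}H_1+C_\alpha\Big\|\int_0^Tr\,dt\Big\|_\infty .$$

Hence $Z\in\mathrm{bmo}$. ∎

## 6. Radner equilibrium in an incomplete market

Let $\mathbb L\subset\mathbb R^d$ be the subspace of traded risks, with orthogonal projection $\Pi$. The model of [18] is the case $d=2$, $\mathbb L=\mathbb R\times\{0\}$ of what follows.

A *market price of risk* is an $\mathbb L$-valued process $\lambda\in\mathrm{bmo}$. A *strategy* is a predictable $\mathbb L$-valued process $\theta$ with $\int_0^T|\theta|^2dt<\infty$ a.s. Its gains are

$$X^\theta=\int_0^\cdot\theta\cdot(dW+\lambda\,dt).$$

Let $\mathcal Q$ be the set of probabilities $Q\sim P$ whose density lies in $L^q$ for some $q>1$. Write $dQ/dP=\mathcal E(-\int v^Q\cdot dW)_T$. A strategy is *admissible* if $X^\theta$ is a $Q$-supermartingale for every $Q\in\mathcal Q$ with $\Pi v^Q=\lambda$.

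Agent $i\in\{1,\dots,n\}$ has the monetary utility

$$\mathcal U^i(G)=\inf_{Q\in\mathcal Q}E^Q\Big[G+\int_0^Tg^i_t(v^Q_t)\,dt\Big].$$

An expectation is taken to be $+\infty$ if the positive part is not integrable. The penalty $g^i$ is predictable and $C^2$ in $v$, and satisfies

$$g^i_t(0)=0,\qquad\nabla g^i_t(0)=0,\qquad\delta_iI\le D^2g^i_t\le\Delta I$$

for positive constants $\delta_i,\Delta$. The choice $g^i=\delta_i|v|^2/2$ gives exponential utility: $\mathcal U^i(G)=-\delta_i\log Ee^{-G/\delta_i}$.

As in [18], the endowment $\xi^i$ is assumed to be of *entropic BMO* type. This means that $\xi^i=V^i_T$, where

$$dV^i=\frac{|\zeta^i|^2}{2\delta_i}\,dt+\zeta^i\cdot dW,\qquad\zeta^i\in\mathrm{bmo}.$$

Every bounded endowment qualifies, with $V^i_t=-\delta_i\log E_te^{-\xi^i/\delta_i}$.

**Theorem C.** *An equilibrium exists. That is, there are a market price of risk $\lambda$ and admissible strategies $\theta^1,\dots,\theta^n\in\mathrm{bmo}$ such that $\sum_i\theta^i=0$ and each $\theta^i$ maximizes $\mathcal U^i(\xi^i+X^\theta_T)$ over admissible $\theta$.*

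*Proof.* We use two standard facts about a process $\zeta\in\mathrm{bmo}$ [19]. First, $|\int_0^T\zeta\cdot dW|$ and $\int_0^T|\zeta|^2dt$ have finite exponential moments of some positive order. Second, $\mathcal E(\int\zeta\cdot dW)$ is a martingale bounded in $L^q$ for some $q>1$.

**The system.** Let $h^i_t$ be the convex conjugate of $g^i_t$. It is strictly convex, its gradient has linear growth, and

$$\frac{|w|^2}{2\Delta}\le h^i_t(w)\le\frac{|w|^2}{2\delta_i}.$$

For $z\in\mathbb R^{n\times d}$, let $(\theta^i(t,z))_i$ be the unique minimizer of $\sum_ih^i_t(z^i+\theta^i)$ subject to $\theta^i\in\mathbb L$ and $\sum_i\theta^i=0$. Comparison with $\theta=0$ gives $|\theta^i|\le C|z|$. By uniqueness, the minimizer is continuous in $z$ and predictable.

Put $v^i=\nabla h^i_t(z^i+\theta^i)$. The first-order conditions say that $\lambda:=\Pi v^i$ does not depend on $i$. Define

$$f^i(t,z)=\lambda\cdot\theta^i-h^i_t(z^i+\theta^i).$$

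Since $\lambda\cdot\theta^i=v^i\cdot\theta^i$, convexity and the constraint $\sum_i\theta^i=0$ give

$$-f^i\le h^i_t(z^i)\le\frac{|z^i|^2}{2\delta_i},\qquad\sum_if^i\le0.\tag{10}$$

Take $a_i=-e_i/\delta_i$ for $i\le n$, and $a_{n+1}=\varepsilon(1,\dots,1)$. These vectors positively span $\mathbb R^n$. By (10), condition (2) holds in the form (b), with $\rho=\beta=0$.

Since $e^{-V^i/\delta_i}$ is a martingale, $Ee^{a_i\cdot\xi}<\infty$ for $i\le n$. For small $\varepsilon>0$, also $Ee^{a_{n+1}\cdot\xi}<\infty$. Theorem A(b) therefore gives a solution $(Y,Z)$.

**The bmo estimate.** By (10) and the class (D) property, $e^{-Y^i/\delta_i}$ and $\sum_iY^i$ are submartingales. Hence

$$Y^i_t\ge V^i_t,\qquad\sum_iY^i_t\le E_t\sum_i\xi^i\le\sum_iV^i_t+C.$$

So $\bar Y=(Y^i-V^i)/\delta_i$ is bounded. Its diffusion coefficient is $\bar Z=(Z^i-\zeta^i)/\delta_i$, and by (10) its drift is at most $|\bar Z|^2+|\zeta^i/\delta_i|^2$.

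The bounded process $e^{-4\bar Y}$ therefore has drift at least $4e^{-4\bar Y}(|\bar Z|^2-|\zeta^i/\delta_i|^2)$. Localization gives $\bar Z\in\mathrm{bmo}$. Thus $Z$ is in bmo, and so are $\theta^i$, $v^i$ and $\lambda$ evaluated along $Z$.

**Optimality.** Let $Q\in\mathcal Q$, $W^Q=W+\int v^Qdt$ and $w=Z^i+\theta^i$. The BSDE gives

$$\xi^i+X^{\theta^i}_T+\int_0^Tg^i(v^Q)\,dt=Y^i_0+\int_0^T\big[h^i(w)+g^i(v^Q)-w\cdot v^Q\big]dt+\int_0^Tw\cdot dW^Q.$$

By Hölder's inequality, the integral of any bmo process against $W^Q$ is a square-integrable $Q$-martingale. The bracket is nonnegative by Fenchel's inequality. It vanishes for the measure $Q^i\in\mathcal Q$ with $v^{Q^i}=v^i$. Hence $\mathcal U^i(\xi^i+X_T^{\theta^i})=Y^i_0$, and the infimum is attained at $Q^i$.

If $\Pi v^Q=\lambda$, then $X^{\theta^i}=\int\theta^i\cdot dW^Q$ is a $Q$-martingale. So $\theta^i$ is admissible. Finally, $\Pi v^i=\lambda$, so every admissible $\theta$ satisfies

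$$\mathcal U^i(\xi^i+X^\theta_T)\le Y^i_0+E^{Q^i}\big[X^\theta_T-X^{\theta^i}_T\big]\le Y^i_0.\qquad∎$$

## 7. Path-dependent games

Each player $i\le n$ chooses a predictable control $u_i$ with values in a nonempty compact subset $U_i$ of a Euclidean space. Let the drift $B(t,u)\in\mathbb R^d$ and the running rewards $c^i(t,u)$ be bounded, predictable, and continuous in $u=(u_1,\dots,u_n)$. Let $\xi\in L^2$. Player $i$ maximizes

$$J^i(u)=E^u\Big[\xi^i+\int_0^Tc^i(t,u_t)\,dt\Big],\qquad\frac{dP^u}{dP}=\mathcal E\Big(\int B(t,u_t)\cdot dW_t\Big)_T.$$

Put $H^i(t,z,u)=z^i\cdot B(t,u)+c^i(t,u)$. Let $\mathcal N(t,z)$ be the set of Nash equilibria of the static game with payoffs $H^i(t,z,\cdot)$.

**Theorem D.** *The game has a Nash equilibrium in each of the following cases.*

*(i) There is a selection $u^*(t,z)\in\mathcal N(t,z)$, measurable for the product of the predictable and Borel σ-fields, such that $H(t,z,u^*(t,z))$ is continuous in $z$.*

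*(ii) The sets $U_i$ are convex, and $B$ and the $c^i$ are affine in $u$.*

Condition (i) is the generalized Isaacs condition used for Markovian games in [11]. Case (ii) includes bang-bang games, whose Hamiltonians are discontinuous.

*Proof.* We first find a solution $(Y,Z,F)$ of (3) and a control $\hat u$ such that, a.e.,

$$\hat u_t\in\mathcal N(t,Z_t),\qquad F_t=H(t,Z_t,\hat u_t).\tag{11}$$

In case (i), apply Theorem B to $f(t,z)=H(t,z,u^*(t,z))$ and set $\hat u_t=u^*(t,Z_t)$.

In case (ii), a player's best responses do not depend on the other players' actions. So $\mathcal N(t,z)$ is a product of nonempty compact convex sets, and it has closed graph in $z$. Its affine image $H(t,z,\mathcal N(t,z))$ is compact, convex and upper semicontinuous in $z$.

Let $u^*(t,z)$ be the point of least norm in $\mathcal N(t,z)$, and apply Theorem B to $f=H(t,z,u^*(t,z))$. By (4), $F_t\in H(t,Z_t,\mathcal N(t,Z_t))$ a.e. The actions satisfying (11) thus form a nonempty compact set. It is the zero set of a function that is predictable in $(t,\omega)$ and continuous in $u$, so it has a predictable selection $\hat u$.

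Now let $u$ differ from $\hat u$ only in coordinate $i$. The density of $P^u$ is in $L^2$, so $\int Z^i\cdot(dW-B(t,u_t)\,dt)$ is a $P^u$-martingale. Hence

$$Y^i_0-J^i(u)=E^u\int_0^T\big[H^i(t,Z_t,\hat u_t)-H^i(t,Z_t,u_t)\big]dt\ge0,$$

with equality for $u=\hat u$. ∎

## References

1. D. Abreu, D. Pearce, E. Stacchetti, Toward a theory of discounted repeated games with imperfect monitoring, *Econometrica* 58 (1990).
2. P. Barrieu, N. El Karoui, Monotone stability of quadratic semimartingales with applications to unbounded general quadratic BSDEs, *Ann. Probab.* 41 (2013).
3. D. Becherer, Bounded solutions to backward SDE's with jumps for utility optimization and indifference hedging, *Ann. Appl. Probab.* 16 (2006).
4. A. Bensoussan, J. Frehse, Smooth solutions of systems of quasilinear parabolic equations, *ESAIM Control Optim. Calc. Var.* 8 (2002).
5. N. Bouchemella, P. Raynaud de Fitte, Weak solutions of backward stochastic differential equations with continuous generator, arXiv:1104.1192.
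6. P. Briand, Y. Hu, BSDE with quadratic growth and unbounded terminal value, *Probab. Theory Related Fields* 136 (2006).
7. S. Fan, Y. Hu, S. Tang, Multi-dimensional non-Markovian backward stochastic differential equations of interactively quadratic generators, arXiv:2410.08748.
8. S. Fan, Y. Hu, S. Tang, Systems of quadratic BSDEs with unbounded terminal data, arXiv:2611.29271.
9. C. Frei, G. dos Reis, A financial market with interacting investors: does an equilibrium exist?, *Math. Financ. Econ.* 4 (2011).
10. S. Hamadène, Multidimensional backward stochastic differential equations with uniformly continuous coefficients, *Bernoulli* 9 (2003).
11. S. Hamadène, J.-P. Lepeltier, S. Peng, BSDEs with continuous coefficients and stochastic differential games, *Pitman Res. Notes Math.* 364 (1997).
12. S. Hamadène, P. Mannucci, Regularity of Nash payoffs of Markovian nonzero-sum stochastic differential games, arXiv:1711.02357.
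13. S. Hamadène, H. Shi, Z. Wu, Multidimensional infinite-horizon Markovian backward stochastic differential equations with continuous coefficients and nonzero-sum differential games, arXiv:2610.37141.
14. Y. Hu, S. Tang, Multi-dimensional backward stochastic differential equations of diagonally quadratic generators, *Stochastic Process. Appl.* 126 (2016).
15. J. Jackson, The reverse Hölder inequality for matrix-valued stochastic exponentials and applications to quadratic BSDE systems, arXiv:2202.13886.
16. J. Jackson, G. Žitković, Existence and uniqueness for non-Markovian triangular quadratic BSDEs, arXiv:2101.12302.
17. Yu. Kabanov, C. Stricker, A teachers' note on no-arbitrage criteria, *Séminaire de Probabilités XXXV* (2001).
18. C. Kardaras, H. Xing, G. Žitković, Incomplete stochastic equilibria for dynamic monetary utility, arXiv:1505.07224.
19. N. Kazamaki, *Continuous Exponential Martingales and BMO*, Lecture Notes in Math. 1579 (1994).
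20. M. Kobylanski, Backward stochastic differential equations and partial differential equations with quadratic growth, *Ann. Probab.* 28 (2000).
21. J.-P. Lepeltier, J. San Martín, Backward stochastic differential equations with continuous coefficient, *Statist. Probab. Lett.* 32 (1997).
22. S. Peng, Open problems on backward stochastic differential equations, in *Control of Distributed Parameter and Stochastic Systems* (1999).
23. R. Tevzadze, Solvability of backward stochastic differential equations with quadratic growth, *Stochastic Process. Appl.* 118 (2008).
24. H. Xing, G. Žitković, A class of globally solvable Markovian quadratic BSDE systems and applications, *Ann. Probab.* 46 (2018).
25. *Universal existence and generic uniqueness for quadratic BSDE systems in a two-player stochastic differential game*, arXiv:2609.29762.
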